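\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{inv}[theorem]{Invariant}
\newtheorem{obs}[theorem]{Observation}

\newcommand{\poly}{\mathrm{poly}}
\newcommand{\torso}[2]{#1\langle #2\rangle}
\newcommand{\Sep}{\textsf{Separate}}
\newcommand{\Split}{\textsf{Split}}
\newcommand{\Ins}{\textsf{Insertion}}
\newcommand{\sm}{\setminus}

\title{Maintaining Tree Decompositions of Width $O(k\log k)$\\
in $\poly(k,\log n)$ Worst-Case Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the dynamic treewidth problem, an $n$-vertex graph undergoes edge insertions
and deletions while its treewidth stays at most $k$, and the task is to maintain
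a tree decomposition of small width.

Korhonen (2025) maintains width $9k+8$ in $2^{O(k)}\log n$ \emph{amortized} time
per update. He left open whether any width bounded by a function of $k$ can be
maintained in subpolynomial \emph{worst-case} time, even for fixed $k$. The known
solutions with such a width also take time exponential in $k$, although the static
problem has good polynomial-time approximations.

We remove both limitations. We give a deterministic algorithm that maintains a
tree decomposition of width $O(k\log k)$ in $\poly(k,\log n)$ worst-case time per
update. With randomization the width improves to $O(k\sqrt{\log k})$, which
matches the best static polynomial-time algorithm. Both bounds come from one
reduction to the static problem of finding balanced vertex separators, which
loses only a constant factor. As an application, we obtain a fully dynamic exact
distance oracle for weighted digraphs of treewidth $k$ with $\poly(k,\log n)$
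worst-case update and query time.
\end{abstract}

\section{Introduction}

A \emph{tree decomposition} breaks a graph into small overlapping pieces that are
arranged in a tree. Formally, it assigns a \emph{bag} of vertices to every node of
a tree, so that every edge lies in some bag and the bags containing any given
vertex form a nonempty subtree. Its \emph{width} is the largest bag size minus
one. Tree decompositions are best known as a tool for NP-hard problems, where the
running time is exponential in the width~\cite{CFK15}. They also speed up
tractable problems, such as shortest paths~\cite{CZ00}, matchings and
determinants~\cite{FLPSW18}, and flows~\cite{DY24}. There the running time is
polynomial in the width, so a decomposition is useful even when its width is far
above $\log n$, provided that it can be found in time polynomial in the width.

\paragraph{Dynamic Graphs.}
We consider a graph $G=(V,E)$ on a fixed set of $n$ vertices, initially without
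edges, which is changed by inserting or deleting one edge at a time. We want to
keep a narrow tree decomposition of $G$, deterministically and with a time bound
that holds for every single update.

\paragraph{Treewidth.}
The \emph{treewidth} of $G$ is the smallest width of a tree decomposition of $G$.
We are given a number $k\ge2$ that bounds the treewidth at all times. In the
static setting, the best width known to be attainable in polynomial time is
$O(k\sqrt{\log k})$, due to Feige, Hajiaghayi and Lee~\cite{FHL08}. Under the
Small Set Expansion hypothesis, width $O(k)$ is not attainable~\cite{WAPL14}.
A dynamic algorithm with $\poly(k,\log n)$ update time gives a static
polynomial-time algorithm, by inserting the edges one by one. Hence
$O(k\sqrt{\log k})$ is the natural target for such an algorithm.

\subsection{Main Result}

We maintain a tree decomposition of $G$ with
\begin{itemize}[noitemsep]
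\item width $O(k\log k)$ and $\poly(k,\log n)$ worst-case update time,
deterministically, or
\item width $O(k\sqrt{\log k})$ and the same time bound, which then holds for each
update with high probability against an adaptive adversary.
\end{itemize}
More generally, every polynomial-time algorithm for balanced vertex separators
gives a dynamic algorithm whose width is within a constant factor of the size of
its separators. The precise statement is Theorem~\ref{thm:main}.

The decomposition is stored as an elimination order. Every vertex $v$ has a key
and an explicitly stored bag, and the parent of this bag is the bag of its
smallest-key vertex other than $v$. A parent is therefore found by scanning one
bag. We do not store parent pointers, because one update may change many of them.
They can be stored at the cost of a factor $2^{O(k\log k)}$ in the update time
(see the remark after Theorem~\ref{thm:main}). For fixed $k$ this is still
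polylogarithmic in the worst case.

\subsection{Comparison with Previous Work}

The problem was posed by Bodlaender~\cite{Bod93}, who solved it for $k=2$ with
$O(\log n)$ worst-case update time. Goranci, R\"acke, Saranurak and
Tan~\cite{GRST21} maintain an $n^{o(1)}$-approximate decomposition in $n^{o(1)}$
time, for graphs of maximum degree $n^{o(1)}$. Korhonen, Majewski, Nadara,
Pilipczuk and Soko{\l}owski~\cite{KMNPS23} gave the first solution for every $k$
whose width depends only on $k$. They obtain width $6k+5$ in amortized time
$2^{k^{O(1)}\sqrt{\log n\log\log n}}$. Korhonen~\cite{Kor25} then obtained width
$9k+8$ in amortized time $2^{O(k)}\log n$. He notes that it is unknown whether
even $f(k)\cdot n^{o(1)}$ worst-case time is possible with an approximation ratio
that depends only on $k$.

Our result answers this question for a given bound $k$. It also reduces the
dependence on $k$ from exponential to polynomial, while keeping the width within
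a factor $O(\log k)$ of $k$ and allowing arbitrary degrees. For
$k=\log^{2}n$, say, our update time is polylogarithmic, whereas the bounds
of~\cite{KMNPS23,Kor25} are superpolynomial in $n$. In other respects those
results remain stronger. They give a constant approximation ratio and support
arbitrary dynamic programming schemes, and the dependence on $n$
in~\cite{Kor25} is optimal. The degree of our polynomial is large, and we have
made no attempt to reduce it.

\subsection{Our Techniques}

Every vertex has a \emph{level} between $0$ and $\lceil\log_2 n\rceil$. A
\emph{cluster} is a connected component of the subgraph induced by the levels up
to some threshold. We keep two invariants. The first says that every cluster has
few neighbors and few vertices on its own top level. The second says that the
number of vertices on or above a level decays geometrically.

An insertion is repaired by two sweeps over the levels. The upward sweep splits
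an oversized cluster by promoting a small separator. The downward sweep restores
the geometric decay. If a level is overpopulated, then by counting some cluster on
that level has few vertices on the level below, and we merge these two layers of
the cluster. A merge may call for another split. However, such a merge removes
more vertices from its level than a whole update can add. Each sweep thus performs
at most one split per level, which gives the worst-case bound.

A promoted separator may cut through many lower clusters, and we must keep their
neighborhoods from growing. We therefore use only \emph{minimum} cuts between
vertices that lie outside those clusters. By an exchange argument that goes back
to Thomas~\cite{Tho90} (see also~\cite{BD02}), such a cut never enlarges a
neighborhood. This argument was used algorithmically in~\cite{KL23,KMNPS23}.

The clusters alone give a width with an extra factor $\log n$. As
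in~\cite{Kor25}, we remove the excess by refining each node of a coarse
decomposition. The refinement there relies on exact well-linkedness, which costs
exponential time. We instead let every cluster choose its own system of minimum
cuts, with no regard to the clusters above it, and then superimpose all these
systems. The exchange argument shows that their widths do not add up.

To find the cuts, each cluster stores a small graph that preserves the minimum
cuts between its neighbors. These graphs come from the cut-covering lemma of
Kratsch and Wahlstr\"om~\cite{KW20}, recently derandomized by Koana and
Kumabe~\cite{KK26}. Like~\cite{KMNPS23}, we rebuild only a small upper part of the
hierarchy after each change.

\subsection{Selected Applications}

We state two consequences here and prove them in Appendix~\ref{app:appl}.

\begin{theorem}[Exact distances]\label{thm:dist}
Consider a digraph with nonnegative arc lengths whose underlying undirected graph
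always has treewidth at most $k$. There is a deterministic data structure that
supports arc insertions, arc deletions, length changes and exact distance queries,
each in $\poly(k,\log n)$ worst-case time.
\end{theorem}

\begin{theorem}[Approximating treewidth without a promise]\label{thm:nopromise}
For a given $k$ and an arbitrary fully dynamic graph $G$, there is a deterministic
algorithm with $\poly(k,\log n)$ amortized update time that, after every update,
either holds a tree decomposition of $G$ of width $O(k\log k)$ or correctly
reports that $G$ has treewidth larger than $k$.
\end{theorem}

The earlier bound for distances under such updates was $2^{O(k)}\log n$ amortized
time~\cite{Kor25}.

\subsection{Preliminaries}\label{sec:prelim}

For a vertex set $R$, let $N(R)$ be the set of vertices outside $R$ that have a
neighbor in $R$. The \emph{torso} $\torso HY$ of a graph $H$ on $Y\subseteq V(H)$
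is the graph on $Y$ in which two vertices are adjacent if $H$ has a path between
them with no internal vertex in $Y$. All dictionaries are balanced search trees,
and we assume $n\ge2$.

A \emph{separation} of $H$ is a pair $(P,Q)$ with $P\cup Q=V(H)$ such that every
edge has both ends in $P$ or both ends in $Q$. Its \emph{order} is $|P\cap Q|$. It
is an \emph{$(A,B)$-separation} if $A\subseteq P$ and $B\subseteq Q$. Let
$\kappa_H(A,B)$ be the least order of an $(A,B)$-separation. If $(P,Q)$ attains
it, then $P\cap Q$ is a \emph{minimum $(A,B)$-cut}. Equivalently, a minimum cut is
a smallest vertex set that meets all $A$--$B$ paths. By Menger's theorem there are
$\kappa_H(A,B)$ disjoint $A$--$B$ paths. Each of them meets $P\cap Q$ exactly
once, and lies in $Q\sm P$ from then on.

A separation is \emph{$\theta$-balanced} for a set $J$ if $|J\sm P|\le\theta|J|$
and $|J\sm Q|\le\theta|J|$. In a graph of treewidth at most $k$, every $J$ has a
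$\frac23$-balanced separation of order at most $k+1$~\cite[Chapter~7]{CFK15}.

For a linear order $\prec$ on the vertices of a graph, let $U(v)$ be the set of
vertices $y\succ v$ that can be reached from $v$ by a path whose internal vertices
all precede $v$. The \emph{width} of the order is $\max_v|U(v)|$. We use two
standard facts (see~\cite{Bod98}). First, the bags $\{v\}\cup U(v)$ form a tree
decomposition, where the bag of $v$ is attached to the bag of $\min U(v)$, or to
an empty root bag if $U(v)=\emptyset$. Second, a tree decomposition of width $w$
can be turned in polynomial time into an order of width at most $w$.

Our algorithm calls two static procedures.

\begin{lemma}[Cut covering~\cite{KW20,KK26}]\label{lem:cover}
Given a graph $M$ and a set $X\subseteq V(M)$, one can compute in deterministic
polynomial time a set $Y\supseteq X$ of $O(|X|^3)$ vertices that contains a
minimum $(A,B)$-cut for all $A,B\subseteq X$.
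\end{lemma}

\begin{proof}
Koana and Kumabe~\cite{KK26} prove the following. Given a digraph with disjoint
terminal sets $S$ and $T$, one can compute in deterministic polynomial time a set
of $O((|S|+|T|)^3)$ vertices that contains $S\cup T$ and, for all $A\subseteq S$
and $B\subseteq T$, a smallest vertex set meeting all paths from $A$ to $B$.
Direct the edges of $M$ both ways. For each $x\in X$ add a new source $x^+\in S$
with an arc to $x$, and a new sink $x^-\in T$ with an arc from $x$. In the
resulting set, replace $x^+$ and $x^-$ by $x$.
\end{proof}

An \emph{$s$-separator procedure}, for an integer $s\ge k+1$, receives a graph $M$
and a set $J$ of $9s$ vertices that has a $\frac23$-balanced separation of order
at most $k+1$. In polynomial time it returns a separation of order at most $s$
that is $\frac34$-balanced for $J$.

\begin{lemma}\label{lem:sep}
There is a deterministic $s$-separator procedure with $s=O(k\log k)$, and a
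randomized one with $s=O(k\sqrt{\log k})$.
\end{lemma}

The first part is the region-growing method of~\cite{LR99,GVY96}, and we include
a proof in Appendix~\ref{app:sep}. The second part is the balanced separator
algorithm behind the treewidth approximation of~\cite{FHL08}. Under the above
promise, that algorithm returns a $\frac34$-balanced separation of order
$O(k\sqrt{\log(k+|J|)})$. Its output can be checked, so we may repeat it until it
succeeds.

From now on we fix an $s$-separator procedure \Sep\ with $s=k^{O(1)}$, and set
\[
b=9s,\qquad p=12b,\qquad W=2p,\qquad L=\lceil\log_2 n\rceil,\qquad D=12pL,\qquad
c_i=4pL\cdot2^{L-i}.
\]
A quantity is \emph{small} if it is bounded by $\poly(k,\log n)$.

\section{Invariants for Bounding the Width}\label{sec:inv}

Every vertex $v$ has a level $\ell(v)\in\{0,\dots,L\}$, initially $0$. Let $G_i$
be the subgraph induced by the vertices of level at most $i$. A \emph{cluster} is
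the vertex set $C$ of a connected component of some $G_i$. Its level $\ell(C)$ is
the largest level of a vertex in $C$. Its \emph{core} $Z(C)$ consists of its
vertices of level $\ell(C)$, and its \emph{boundary} is $N(C)$. We write
$X(C)=Z(C)\cup N(C)$. Let $H(C)$ be the graph on $C\cup N(C)$ formed by the edges
of $G$ that have an end in $C$. The \emph{children} of $C$ are the components of
$G[C\sm Z(C)]$. The following facts are immediate from the definitions.

\begin{obs}\label{obs:basic}
Any two clusters are nested or disjoint, and distinct clusters of the same level
are disjoint. The cores partition $V$. Every vertex of $N(C)$ has level above
$\ell(C)$ and lies in the core of a cluster that strictly contains $C$. The
children of $C$ are the maximal clusters strictly inside $C$. The boundary of a
child meets $Z(C)$ and is contained in $X(C)$.
\end{obs}

Call a cluster \emph{good} if $|Z(C)|\le D$ and $|N(C)|\le W$. Let $t_i$ be the
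number of vertices of level at least $i$. Between updates we keep two invariants.

\begin{inv}\label{inv:good}
Every cluster is good. Equivalently, for every $i$, each component of $G_i$ has at
most $D$ vertices of level $i$ and at most $W$ neighbors.
\end{inv}

\begin{inv}\label{inv:decay}
For every $0\le i\le L$ we have $t_i\le c_i$.
\end{inv}

Note that $t_0=n\le c_0$ always holds. Invariant~\ref{inv:decay} is needed only
for the running time. The next lemma is the exchange argument that protects
Invariant~\ref{inv:good}.

\begin{lemma}\label{lem:exchange}
Let $C$ be a cluster, let $A,B\subseteq X(C)$, and let $S$ be a minimum
$(A,B)$-cut in $H(C)$. If $R\subseteq C\sm Z(C)$ is connected, then every
component $R'$ of $G[R\sm S]$ satisfies $|N(R')|\le|N(R)|$.
\end{lemma}

\begin{proof}
Subsets of $C$ have the same neighbors in $G$ and in $H(C)$. Write $S=P\cap Q$ for
an $(A,B)$-separation $(P,Q)$. By symmetry we may assume $R'\subseteq P\sm Q$, and
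then $N(R')\subseteq(S\cap R)\cup(N(R)\cap P)$. Take $|S|$ disjoint $A$--$B$
paths. The path through a vertex $y\in S\cap R$ ends in $B$, which is disjoint
from $R$. So after $y$ it visits a vertex of $N(R)$, and this vertex lies in
$Q\sm P$. The paths are disjoint, hence $|S\cap R|\le|N(R)\sm P|$.
\end{proof}

Every cluster $C$ stores a \emph{cut tree}, which consists of the following.
\begin{itemize}[noitemsep]
\item A rooted binary tree with a set $A_\tau\subseteq X(C)$ at each node $\tau$.
The root has the set $X(C)$, the sets of the two children of an internal node
partition its set, and the leaves have singletons.
\item For each node $\tau$, a minimum $(A_\tau,X(C)\sm A_\tau)$-cut $S_\tau$ in
$H(C)$, with $|S_\tau|\le b$.
\item An order $<_C$ on the set $X^*(C)=X(C)\cup\bigcup_\tau S_\tau$ that has
width at most $3b$ in the torso $\torso{H(C)}{X^*(C)}$.
\end{itemize}
Section~\ref{sec:cuttree} shows how to compute cut trees. No relation is required
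between the cut trees of different clusters.

We now define the order that the algorithm outputs. Let $Y(C)=X^*(C)\cap C$, so
$Z(C)\subseteq Y(C)$. The \emph{owner} of a vertex $v$ is the largest cluster $C$
with $v\in Y(C)$. The \emph{key} of $v$ is the triple consisting of the level of
its owner $C$, the position of $v$ in $<_C$, and the name of $v$. Let $\prec$ be
the lexicographic order of the keys. From here on, $U(v)$ refers to $G$ and
$\prec$.

\begin{obs}\label{obs:region}
Let $C$ be the owner of $v$. Let $Y^+$ be the union of $Y(C')$ over all clusters
$C'\supsetneq C$, and let $R$ be the component of $G[C\sm Y^+]$ that contains $v$.
Then:
\begin{enumerate}[label=(\alph*),noitemsep]
\item $N(C)\cup N(R)\subseteq Y^+$, and all vertices of $Y^+$ come after $v$;
\item the vertices of $R\cap Y(C)$ have owner $C$, and the vertices of $R\sm Y(C)$
precede $v$.
\end{enumerate}
\end{obs}

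Indeed, $N(C)\subseteq Y^+$ by Observation~\ref{obs:basic}. The vertices of $Y^+$
have owners of level above $\ell(C)$, and the vertices of $R\sm Y(C)$ have owners
strictly inside $C$.

\begin{theorem}\label{thm:width}
If Invariant~\ref{inv:good} holds and every cluster has a cut tree, then $\prec$
has width at most $3b+W=243s$.
\end{theorem}

\begin{proof}
Fix $v$, and let $C$, $Y^+$ and $R$ be as in Observation~\ref{obs:region}. If
$C'\supsetneq C$, then $C$ is disjoint from $X(C')$. Hence $C\sm Y^+$ arises from
$C$ by deleting the cuts $S_\tau$ of all clusters $C'\supsetneq C$. Delete these
cuts one at a time, always passing to the component that contains $v$. By
Lemma~\ref{lem:exchange}, applied to the cluster that the cut belongs to, no step
increases the number of neighbors. Thus $|N(R)|\le|N(C)|\le W$.

Let $y\in U(v)\sm N(R)$, and take a path from $v$ to $y$ whose internal vertices
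precede $v$. By (a) this path avoids $N(R)$, so it lies in $R$. By (b) we have
$y\in Y(C)$, and $\prec$ agrees with $<_C$ on $R\cap Y(C)$. The vertices of the
path that lie in $Y(C)$ form a path in $\torso{H(C)}{X^*(C)}$. Its internal
vertices precede $v$ in $<_C$, and $v<_Cy$. As $<_C$ has width at most $3b$, there
are at most $3b$ such vertices $y$.
\end{proof}

\section{Worst-case Algorithm}\label{sec:algo}

In this section we restore the invariants after an update, using three kinds of
\emph{elementary operations}. Call a cluster $C$ of level $i\ge1$ \emph{light} if
it contains at most $3|Z(C)|$ vertices of level $i-1$. The operations are:
\begin{enumerate}[noitemsep]
\item insert or delete an edge;
\item \emph{promote} at most $p$ vertices, that is, raise their levels;
\item \emph{lower} a light cluster $C$, that is, decrease the level of every
vertex of $Z(C)$ by one.
\end{enumerate}
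Call a cluster \emph{tame} if $|Z(C)|\le4D$ and $|N(C)|\le2W$.
Section~\ref{sec:impl} shows that as long as all clusters are tame, the clusters
and their cut trees can be updated in small time after each elementary operation.
Here we take this for granted and count the operations.

\subsection{Splitting a Cluster}

Algorithm~\ref{alg:split} breaks a tame cluster into good pieces by promoting a
few cuts of its cut tree.

\begin{algorithm}[ht]
\caption{\Split$(C)$}\label{alg:split}
\begin{algorithmic}[1]
\STATE $S\leftarrow\emptyset$
\FOR{$(X_0,\theta)\in\{(Z(C),D),\ (N(C),W/2)\}$}
\STATE let all vertices of $X_0$ be unmarked
\WHILE{more than $\theta$ vertices of $X_0$ are unmarked}
\STATE let $\tau$ be a deepest node such that $A_\tau$ has more than $\theta$
unmarked vertices of $X_0$
\STATE add to $S$ the cuts $S_{\tau_1},S_{\tau_2}$ of the two children of $\tau$
\STATE mark all vertices of $A_\tau\cap X_0$
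\ENDWHILE
\ENDFOR
\STATE promote the vertices of $S\cap C$ to level $\ell(C)+1$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:split}
Let $C$ be a tame cluster of level $i<L$, and suppose that all clusters strictly
inside $C$ are good. Then \Split$(C)$ promotes at most $p$ vertices, and afterwards
every cluster of level at most $i$ inside $C$ is good. The components of
$G_0,\dots,G_i$ outside $C$ do not change, and neither do the graphs $G_j$ for
$j>i$.
\end{lemma}

\begin{proof}
In line~5, the node $\tau$ is not a leaf because $\theta\ge1$. Since
$|X_0|\le4\theta$, the while loop runs at most three times for each $X_0$. So $S$
is a union of at most $12$ cuts, and $|S|\le12b=p$.

Two vertices of $X_0$ in the same component of $H(C)-S$ lie on the same side of
every selected cut, that is, both or neither belong to its set $A_{\tau_j}$. So
either both remain unmarked, or both are marked in the same iteration and lie in
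the set of the same child. By the loop condition and the choice of $\tau$, each
component of $H(C)-S$ therefore has at most $\theta$ vertices of $X_0$.

The new components of $G_i$ inside $C$ are the components $C'$ of $G[C\sm S]$.
We have $N(C')\sm S\subseteq N(C)$, and this set lies in the same component of
$H(C)-S$ as $C'$. Hence $C'$ has at most $D$ vertices of level $i$ and at most
$W/2+p=W$ neighbors.

For $j<i$, a new component of $G_j$ inside $C$ is a component of $G[R\sm S]$, where
$R\subseteq C\sm Z(C)$ is an old component of $G_j$. It has no more vertices of
level $j$ than $R$. By Lemma~\ref{lem:exchange}, applied to one cut at a time, it
also has no more neighbors than $R$. The last claim holds because only vertices of
$C$ are promoted, and only to level $i+1$.
\end{proof}

\subsection{Insertions}

Suppose that both invariants hold and that the edge $uv$ is inserted.
Algorithm~\ref{alg:ins} first sweeps upward to restore Invariant~\ref{inv:good},
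and then sweeps downward to restore Invariant~\ref{inv:decay}.

\begin{algorithm}[ht]
\caption{\Ins$(u,v)$}\label{alg:ins}
\begin{algorithmic}[1]
\STATE add the edge $uv$ to $G$
\FOR{$i=0,1,\dots,L-1$}
\IF{some cluster $C$ of level $i$ is not good}
\STATE \Split$(C)$
\ENDIF
\ENDFOR
\FOR{$i=L,L-1,\dots,1$}
\WHILE{$t_i>c_i$}
\STATE pick a light cluster $C$ of level $i$ and lower it
\ /* now $C$ has level $i-1$ */
\IF{$|Z(C)|>D$}
\STATE \Split$(C)$
\ENDIF
\ENDWHILE
\ENDFOR
\end{algorithmic}
\end{algorithm}

\paragraph{Correctness and Runtime Analysis}

\begin{lemma}\label{lem:up}
All clusters are tame throughout lines 1--4, and Invariant~\ref{inv:good} holds
after these lines.
\end{lemma}

\begin{proof}
Assume $\ell(u)\le\ell(v)$. For $i\ge\ell(u)$, let $R_i$ be the component of $G_i$
that contains $u$ just after line~1. No other component of any $G_i$ contains $u$
or $v$, so no other component is affected by line~1. The set $R_i$ is either a
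union of at most two old components, or an old component with at most one new
neighbor. So it has at most $2D$ vertices of level $i$ and at most $2W$ neighbors.

We claim that when iteration $i$ starts, all clusters of level below $i$ are good,
and every cluster that is not good is one of the sets $R_j$ with $j\ge i$. This
holds for $i=0$. Suppose it holds for $i$. The earlier iterations did not change
the graphs $G_j$ for $j\ge i$. Only iteration $i-1$ can have added vertices to
level $i$, and it added at most $p$, all in $R_i$. Hence the only cluster of level
$i$ that may fail to be good is $R_i$, and it is tame because $2D+p\le4D$. If it
is not good, then Lemma~\ref{lem:split} applies and gives the claim for $i+1$.

Finally, a cluster of level $L$ has an empty boundary. Its core has at most
$t_L\le c_L+p\le D$ vertices, so it is good.
\end{proof}

\begin{lemma}\label{lem:down}
In lines 5--9, a light cluster exists whenever one is needed, all clusters are
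tame, and Invariant~\ref{inv:good} holds after every iteration of the while loop.
For each $i$, the while loop makes at most $2pL$ iterations and at most one call
to \Split. At the end, Invariant~\ref{inv:decay} holds.
\end{lemma}

\begin{proof}
We argue by induction on the iterations of the while loop. Consider an iteration
on level $i$. So far there have been at most $L$ splits in the upward sweep and at
most one per level in the downward sweep. The counters $t_j$ grow only through
promotions, so
\begin{equation}\label{eq:excess}
t_j\le c_j+2pL\qquad\text{for all }j.
\end{equation}
An iteration on level $i$ moves vertices only among the levels up to $i$, and so
does not change $t_j$ for $j>i$. The loop for level $i+1$ has ended, hence
$t_{i+1}\le c_i/2$. (For $i=L$ we have $t_{L+1}=0$.)

Let $n_j=t_j-t_{j+1}$ be the number of vertices of level $j$. From $t_i>c_i$ we get
$n_i>c_i/2$. From~\eqref{eq:excess} and $2pL\le c_i/2$ we get
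\[
n_{i-1}<(2c_i+2pL)-c_i\le\tfrac32c_i<3n_i .
\]
The clusters of level $i$ are disjoint and their cores have $n_i$ vertices in
total, so one of them is light.

Let $C$ be the chosen cluster, and let $z\le D$ be the size of its core. After it
is lowered, $C$ is a cluster of level $i-1$ with the same boundary and with a core
of size at most $4z\le4D$. Its children of level $i-1$ cease to be clusters, and
no other cluster changes. If the new core has at most $D$ vertices, then
Invariant~\ref{inv:good} holds and $t_i$ has dropped by $z\ge1$.

Otherwise $z>D/4=3pL$, and $C$ is split. By Lemma~\ref{lem:split}, all clusters of
level below $i$ inside $C$ are then good. The set $C$ is again a cluster of level
$i$, with the same boundary and a core of size at most $p$, so it is good too. In
this case $t_i$ has dropped by more than $3pL-p\ge2pL$. By~\eqref{eq:excess} the
loop for level $i$ now ends.

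Thus there is at most one split on level $i$. Every iteration decreases $t_i$, so
by~\eqref{eq:excess} there are at most $2pL$ iterations. Once $t_i\le c_i$, later
iterations do not change $t_i$.
\end{proof}

\subsection{Deletions}

To delete an edge, we remove it from $G$ and leave all levels as they are.

\begin{lemma}\label{lem:del}
Deleting an edge preserves both invariants.
\end{lemma}

\begin{proof}
The counters $t_i$ do not change. Every new component $R'$ of $G_i$ lies inside an
old component $R$. The neighbors of $R'$ have level above $i$, so
$N(R')\subseteq N(R)$.
\end{proof}

\subsection{Conclusion}

Lemmas~\ref{lem:up}--\ref{lem:del} give the following.

\begin{theorem}\label{thm:ops}
Invariants~\ref{inv:good} and~\ref{inv:decay} can be maintained with $O(s\log^2n)$
elementary operations per insertion and one per deletion, in the worst case. All
clusters are tame at all times.
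\end{theorem}

\section{An Efficient Implementation}\label{sec:impl}

We now carry out each elementary operation in small time, assuming that all
clusters are tame before and after it. A cluster may be huge and may have very many
children, so we store neither its vertex set nor the list of its children.

\subsection{Rebuilding the Clusters}\label{sec:rebuild}

The record of a cluster $C$ holds its level, core and boundary, its cut tree, and
a graph $K(C)$ that is described in Section~\ref{sec:sketch}. Every vertex points
to the cluster whose core contains it. For vertices $a,x,y$, not necessarily
distinct, and a level $j$, we keep the list
\[
\Lambda(a,x,y;j)=\{C:\ \ell(C)=j\text{ and }a,x,y\in N(C)\}
\]
together with its length. Only nonempty lists are stored, and a cluster appears in
at most $(2W)^3$ of them. We also keep the counters $t_i$ and, for each level, a
list of the light clusters and a list of the clusters that are not good.

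The smallest cluster that strictly contains $C$ is the one whose core contains a
vertex of $N(C)$ of lowest level. So we can list the at most $L+1$ clusters that
contain a given vertex in small time. For $T\subseteq V$, let $F(T)$ be the union
of the cores of all clusters that meet $T$. Clearly $T\subseteq F(T)$.

\begin{lemma}\label{lem:prefix}
Let $F=F(T)$. A cluster meets $F$ if and only if it meets $T$. The components of
$G-F$ are the maximal clusters disjoint from $T$. If $|T|$ is small, then $F$ and
$\torso GF$ can be computed in small time.
\end{lemma}

\begin{proof}
A cluster that contains a core vertex of a cluster $C'$ contains all of $C'$. This
gives the first claim. Consequently the maximal clusters disjoint from $T$ partition
$V\sm F$. They are connected, and their boundaries lie in $F$ by
Observation~\ref{obs:basic}. This gives the second claim.

It follows that $x,y\in F$ are adjacent in $\torso GF$ exactly if $xy\in E$ or some
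list $\Lambda(x,x,y;j)$ contains a cluster disjoint from $T$. At most $|T|$
clusters of level $j$ meet $T$, and we know them. So it suffices to read $|T|+1$
entries of each list.
\end{proof}

Given an elementary operation, we choose a small set $T$ as follows. For an edge
update, $T$ consists of the two endpoints. For a promotion, $T$ is the promoted
set. For lowering a cluster $C$ of level $i$, the set $T$ consists of the vertices
of levels $i$ and $i-1$ in $C$.

These last vertices are easy to find. The clusters of level $i-1$ inside $C$ are
exactly the members of the lists $\Lambda(a,a,a;i-1)$ with $a\in Z(C)$. Reading at
most $3|Z(C)|+1$ entries of each of these lists shows whether $C$ is light, and if
it is, reveals all its vertices of level $i-1$.

\begin{lemma}\label{lem:rebuild}
A cluster $C$ disjoint from $T$ remains a cluster after the operation, with the
same graph $H(C)$ and the same levels inside $C$. The number of other clusters,
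before and after the operation, is small. The levels, cores and boundaries of the
new ones can be computed in small time.
\end{lemma}

\begin{proof}
Let $C$ be disjoint from $T$. No level in $C$ and no edge incident to $C$ changes.
The vertices of $N(C)$ keep levels above $\ell(C)$. This could only fail when the
core of a cluster of level $i$ is lowered, but a cluster that is adjacent to that
core and disjoint from $T$ has level at most $i-2$. This proves the first claim.
We say that these clusters \emph{survive}.

Compute $F=F(T)$ and $\torso GF$ with respect to the old clusters, using the new
edge set in the test $xy\in E$. This gives the torso of the new graph. Every vertex
outside $F$ lies in the core of a surviving cluster. So the cores of the other
clusters partition $F$, both before and after the operation.

Let $a\in F$ have new level $i$. Let $F_a$ be the component containing $a$ in the
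subgraph of $\torso GF$ induced by the vertices of new level at most $i$. Every
component of $G-F$ is a surviving cluster, so its vertices have lower levels than
all its neighbors. Hence the component of $G_i$ that contains $a$ consists of $F_a$
and the components of $G-F$ adjacent to $F_a$. Its core is the set of vertices of
level $i$ in $F_a$, and its boundary is the neighborhood of $F_a$ in $\torso GF$.
\end{proof}

We \emph{destroy} the records of the clusters that meet $T$, \emph{create} records
for the new clusters, and update the lists and counters. The records of the
surviving clusters stay valid, because their correctness depends only on $H(C)$
and on the levels inside $C$. It remains to compute $K(C)$ and a cut tree for every
created cluster $C$. We do so in increasing order of level.

\subsection{Sketches}\label{sec:sketch}

Let $H$ be a graph and $X\subseteq V(H)$. A graph $M$ with
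$X\subseteq V(M)\subseteq V(H)$ is a \emph{sketch} of $(H,X)$ if
\begin{enumerate}[label=(S\arabic*),noitemsep]
\item $M$ contains the torso $\torso H{V(M)}$, and
\item $\kappa_M(A,B)\le\kappa_H(A,B)$ for all $A,B\subseteq X$ with
$\kappa_H(A,B)\le b$.
\end{enumerate}
By (S1), if a path of $H$ has both ends in $M$, then its vertices in $V(M)$ form a
path of $M$. So a set that meets all $A$--$B$ paths of $M$ also meets all $A$--$B$
paths of $H$. Together with (S2) this gives the following.

\begin{obs}\label{obs:mincut}
If $A,B\subseteq X$, then every minimum $(A,B)$-cut of $M$ of size at most $b$ is
a minimum $(A,B)$-cut of $H$.
\end{obs}

The graph $K(C)$ is a sketch of $(H(C),N(C))$ with $O(W^3)$ vertices. To compute
it we look at only a small number of children of $C$. Keeping a bounded number of
witnesses for each pair of vertices is an idea from dynamic treedepth
algorithms~\cite{DKT14,CCD21}.

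\begin{lemma}\label{lem:sketch}
Given $K(C')$ for all clusters $C'\subsetneq C$, we can compute in small time a
sketch $M(C)$ of $(H(C),X(C))$, and the graph $K(C)$.
\end{lemma}

\begin{proof}
For $a\in Z(C)$, every member of a list $\Lambda(a,x,y;j)$ lies strictly inside
$C$. Call two distinct vertices $x,y\in X(C)$ a \emph{thick pair} if some list
$\Lambda(a,x,y;j)$ with $a\in Z(C)$ has more than $b$ members. Call a child of $C$
\emph{relevant} if its boundary contains two distinct vertices that are not a thick
pair.

Every child has a neighbor in $Z(C)$. So every relevant child belongs to a list
$\Lambda(a,x,y;j)$ that has at most $b$ members, with $a\in Z(C)$ and
$x,y\in X(C)$. A member of such a list is a child of $C$ exactly if its boundary
has no vertex of level below $\ell(C)$. Hence there are at most $b(L+1)|X(C)|^3$
relevant children, and we can find them in small time. Let $M(C)$ be the union of
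\begin{itemize}[noitemsep]
\item the subgraph of $H(C)$ induced by $X(C)$,
\item an edge $xy$ for every thick pair $x,y$, and
\item the graphs $K(C')$ of the relevant children $C'$.
\end{itemize}

For (S1), take a path of $H(C)$ that has its ends in $M(C)$ and no internal vertex
in $M(C)$. Either it is an edge inside $X(C)$, or it is a path of $H(C')$ for a
single child $C'$. If $C'$ is relevant, then the two ends are adjacent in $K(C')$.
Otherwise they lie in $N(C')$ and form a thick pair.

For (S2), take an $(A,B)$-separation $(P,Q)$ of $H(C)$ of order at most $b$, where
$A,B\subseteq X(C)$. We transform the graph into $M(C)$ and adapt the separation.
A thick pair has more than $b$ disjoint clusters adjacent to both of its vertices.
One of them avoids $P\cap Q$, so the pair lies inside $P$ or inside $Q$. We may
therefore add all thick pairs as edges. Next we delete the children that are not
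relevant.

Finally we replace $H(C')$ by $K(C')$ for one relevant child $C'$ at a time. The
current separation $(P,Q)$ induces a $(P\cap N(C'),\,Q\cap N(C'))$-separation of
$H(C')$ of order at most $b$. By (S2), the graph $K(C')$ has such a separation of
no larger order. Use it on the vertices of $K(C')$, and use $(P,Q)$ on all other
vertices. A vertex of $N(C')$ may join a second side, but it does not leave a side.
So the result is an $(A,B)$-separation, and the order has not grown. This proves
(S2).

Now apply Lemma~\ref{lem:cover} to $M(C)$ and $N(C)$, obtaining a set $Y$, and let
$K(C)=\torso{M(C)}Y$. Property (S1) is inherited from $M(C)$. For
$A,B\subseteq N(C)$, a minimum $(A,B)$-cut of $M(C)$ contained in $Y$ meets all
$A$--$B$ paths of $K(C)$. This gives (S2).
\end{proof}

\subsection{Computing a Cut Tree}\label{sec:cuttree}

This is the only place where we use the bound on the treewidth. The first step
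below follows the approach of Oum and Seymour~\cite{OS06} to approximating
branch-width.

\begin{lemma}\label{lem:cuttree}
Given $M(C)$, we can compute a cut tree of $C$ in small time.
\end{lemma}

\begin{proof}
Write $M=M(C)$ and $X=X(C)$. For $A\subseteq X$ let
$\lambda(A)=\kappa_M(A,X\sm A)$. Call an $(A,X\sm A)$-separation of $M$
\emph{optimal for $A$} if its order is $\lambda(A)$. Such a separation is found by
a maximum flow computation. The \emph{meet} of two separations $(P,Q)$ and
$(P',Q')$ is the separation $(P\cap P',Q\cup Q')$, and their \emph{join} is
$(P\cup P',Q\cap Q')$. The orders of the meet and the join add up to
$|P\cap Q|+|P'\cap Q'|$.

\medskip\noindent\emph{Step 1: the tree.}
We have $\lambda(X)=0$. It suffices to split any set $A$ with $|A|\ge2$ and
$\lambda(A)\le b$ into two nonempty parts, each with $\lambda\le b$. If
$\lambda(A)<b$, we split off any one vertex $a$. This works because
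$\lambda(\{a\})\le1$ and $\lambda(A\sm\{a\})\le\lambda(A)+1$.

Suppose that $\lambda(A)=b$. Take a separation $(P,Q)$ that is optimal for $A$, and
$b$ disjoint paths in $M$ from $A$ to $X\sm A$. Let $J$ be the set of their ends in
$X\sm A$. The graph $H(C)$ has treewidth at most $k$, so it has a separation
$(P_0,Q_0)$ of order at most $k+1$ that is $\frac23$-balanced for $J$. By (S2),
applied to $J\cap P_0$ and $J\cap Q_0$, so does $M$. Since $|J|=9s$, the procedure
\Sep\ returns a separation $(P',Q')$ of $M$ of order at most $s$ that is
$\frac34$-balanced for $J$. Let $A_1=A\cap P'$ and $A_2=A\sm P'$.

The meet of $(P,Q)$ and $(P',Q')$ is an $(A_1,X\sm A_1)$-separation. Its order is
at most $s+|(P\cap Q)\sm Q'|$. From each vertex of $(P\cap Q)\sm Q'$, follow its
path to $J$. This subpath either meets $P'\cap Q'$ or ends in $J\sm Q'$, and the
subpaths are disjoint. Therefore
\[
\lambda(A_1)\le s+s+\tfrac34b<b .
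\]
The same argument, with $(Q',P')$ in place of $(P',Q')$, gives $\lambda(A_2)<b$.
In particular neither part equals $A$, so both are nonempty.

\medskip\noindent\emph{Step 2: nested cuts.}
Let $A\subseteq A'$, and take optimal separations for $A$ and for $A'$. Their meet
is an $(A,X\sm A)$-separation and their join is an $(A',X\sm A')$-separation.
Comparing orders shows that the meet is optimal for $A$.

We choose optimal separations $(P_\tau,Q_\tau)$ for the sets $A_\tau$ from the top
down. The root gets $(V(M),\emptyset)$. Let $\tau$ have children $\tau_1,\tau_2$.
For $\tau_1$, take the meet of any optimal separation with $(P_\tau,Q_\tau)$. For
$\tau_2$, take the meet of any optimal separation with $(P_\tau,Q_\tau)$ and with
$(Q_{\tau_1},P_{\tau_1})$. The last of these is optimal for
$X\sm A_{\tau_1}\supseteq A_{\tau_2}$. We obtain
\begin{equation}\label{eq:nested}
P_{\tau_1}\subseteq P_\tau\cap Q_{\tau_2},\qquad
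P_{\tau_2}\subseteq P_\tau\cap Q_{\tau_1},\qquad
Q_\tau\subseteq Q_{\tau_1}\cap Q_{\tau_2}.
\end{equation}
Let $S_\tau=P_\tau\cap Q_\tau$. Then $|S_\tau|\le b$, and by
Observation~\ref{obs:mincut} it is a minimum $(A_\tau,X\sm A_\tau)$-cut of $H(C)$.

\medskip\noindent\emph{Step 3: the order.}
Let $\beta_\tau=P_\tau\cap Q_{\tau_1}\cap Q_{\tau_2}$ for an internal node, and
$\beta_\tau=P_\tau$ for a leaf. By~\eqref{eq:nested} we have
$S_\tau\subseteq\beta_\tau$ for every node. For an internal node we also have
$\beta_\tau\cap P_{\tau_j}=S_{\tau_j}$ and
$P_{\tau_1}\cap P_{\tau_2}\subseteq S_{\tau_1}\cap S_{\tau_2}$. Every vertex and
every edge of $M[P_\tau]$ lies inside $P_{\tau_1}$, $P_{\tau_2}$ or $\beta_\tau$.
By induction from the leaves, the sets $\beta_\tau$ form a tree decomposition of
$M$, in which the bags of $\tau$ and its parent intersect in $S_\tau$.

Let $X^*=X\cup\bigcup_\tau S_\tau$. A vertex outside $X^*$ lies in only one bag.
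Hence every component of $M-X^*$ lies in a single bag, together with its neighbors.
So the sets $\beta_\tau\cap X^*$ form a tree decomposition of $\torso M{X^*}$, and
this graph contains $\torso{H(C)}{X^*}$ by (S1).

To bound the bags, let $y\in\beta_\tau\cap X^*$ lie neither in $S_\tau$ nor in the
cut of a child of $\tau$. Then $y$ lies in no other bag, so it is in no cut at all,
and $y\in X$. As $y\notin Q_\tau$, we get $y\in A_\tau$. If $\tau$ were internal,
then $y\in A_{\tau_j}\cap Q_{\tau_j}\subseteq S_{\tau_j}$ for some $j$, a
contradiction. So $\tau$ is a leaf and $A_\tau=\{y\}$. Thus every bag has at most
$3b$ vertices of $X^*$, and we obtain an order $<_C$ of width at most $3b$.
\end{proof}

\subsection{Updating the Bags}\label{sec:bags}

After the last elementary operation of an update, we refresh the stored keys and
sets $U(v)$. Every set $Y(C)$ is small, since a cut tree has fewer than $2|X(C)|$
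nodes.

\begin{lemma}\label{lem:bag}
The key of a given vertex $v$ and the set $U(v)$ can be computed in small time.
\end{lemma}

\begin{proof}
The owner and the key are found by going through the clusters that contain $v$.
Let $C$, $Y^+$ and $R$ be as in Observation~\ref{obs:region}. Compute
$F=F(Y(C)\cup Y^+)$, the torso $\torso GF$, and the keys of the vertices of $F$. We
claim that $U(v)$ is the set of vertices $y\succ v$ that can be reached from $v$ in
$\torso GF$ through vertices that precede $v$.

The proof of Theorem~\ref{thm:width} shows that
$U(v)\subseteq N(R)\cup Y(C)\subseteq F$. So every vertex of $U(v)$ is reached in
this way. Conversely, expand such a path of the torso to a walk in $G$. The
vertices of $N(R)$ lie in $F$ and come after $v$, so the internal vertices of the
walk lie in $R$. Those outside $F$ lie in $R\sm Y(C)$, and hence precede $v$.
\end{proof}

Let $T_0$ be the union of the sets $Y(C)$ over all clusters that were destroyed or
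created during the update. Let $T_1$ be the union of the sets $Y(C)$ over all
current clusters that meet $T_0$. Both sets are small, and $T_0\subseteq T_1$. We
apply Lemma~\ref{lem:bag} to every vertex of $T_1$.

\begin{lemma}\label{lem:unchanged}
If $v\notin T_1$, then the update changes neither the key of $v$ nor $U(v)$.
\end{lemma}

\begin{proof}
A vertex outside $T_0$ keeps its owner and its key. So the owner $C$ of $v$ has
survived the whole update, and $H(C)$ is unchanged. Since $v\in Y(C)\sm T_1$, the
cluster $C$ is disjoint from $T_0$, and no key in $C$ has changed. The vertices of
$N(C)$ come after $v$ both before and after the update. Hence $U(v)$ is determined
by $H(C)$ and the keys in $C$.
\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{thm:main}
Let $G$ be a fully dynamic graph on $n$ vertices whose treewidth is at most $k$ at
all times. Given an $s$-separator procedure with $s=k^{O(1)}$, one can maintain an
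elimination order of $G$ and the bags of its tree decomposition, such that:
\begin{itemize}[noitemsep]
\item the width is at most $243s$,
\item every edge insertion and edge deletion takes $\poly(k,\log n)$ worst-case
time,
\item the space and the initialization time are $n\cdot\poly(k,\log n)$, and
\item the algorithm is deterministic, apart from its calls to the procedure.
\end{itemize}
In particular, width $O(k\log k)$ is achieved deterministically. Width
$O(k\sqrt{\log k})$ is achieved by a randomized algorithm that is always correct,
and that meets the time bound in each update with high probability against an
adaptive adversary.
\end{theorem}

\begin{proof}
Initially all levels are $0$ and all clusters are singletons, so both invariants
hold. By Theorem~\ref{thm:ops}, an update consists of a small number of elementary
operations on tame clusters. Each takes small time by Lemmas~\ref{lem:rebuild},
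\ref{lem:sketch} and~\ref{lem:cuttree}. The bags are refreshed in small time by
Lemmas~\ref{lem:bag} and~\ref{lem:unchanged}, and Theorem~\ref{thm:width} bounds
the width. There are at most $n$ clusters, each with a record of small size. The
two special cases follow from Lemma~\ref{lem:sep}. In the randomized case every
call to \Sep\ uses fresh random bits and is repeated until it succeeds. With high
probability $O(\log n)$ repetitions suffice, whatever its input is.
\end{proof}

\noindent{\bf Remark:}
Parent pointers can be stored as well, in $2^{O(s)}\poly(k,\log n)$ worst-case time
per update. For every distinct nonempty set $U$ among the sets $U(v)$, keep an
extra node with bag $U$, and store these nodes in a dictionary. Attach the bag of
$v$ to the node of $U(v)$, and attach the node of $U$ to the bag of $\min U$, which
contains $U$. If $\min U$ changes from $x$ to $y$, then the key of $x$ or of $y$
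has changed. Moreover, $U$ is a subset of the old bag of $x$ and of the new bag of
$y$. So it suffices to go through all subsets of the old and new bags of the
vertices of $T_1$.

\appendix

\section{Selected Applications}\label{app:appl}

\paragraph{Exact distances.}
We store shortcuts across the clusters, as is done for a fixed graph
in~\cite{CZ00,DSW16}. Adding or comparing two lengths counts as one step.

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
Maintain the clusters of the underlying undirected graph. A change to an arc $uv$
that leaves this graph as it is counts as an elementary operation with
$T=\{u,v\}$. For every cluster $C$ and distinct $x,y\in N(C)$, we store a value
$\delta_C(x,y)$ with two properties. If it is finite, it is the length of a walk
from $x$ to $y$ in $H(C)$. It is at most the length of every path from $x$ to $y$
whose internal vertices lie in $C$ and include a vertex of $Z(C)$.

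Let $\mu(x,y)$ be the minimum of the length of the arc $xy$ and of all stored
values $\delta_C(x,y)$. We keep these values in one search tree per ordered pair.
Consider a path from $x$ to $y$ whose internal vertices have lower levels than both
$x$ and $y$. We claim that its length is at least $\mu(x,y)$. If it is not a single
arc, let $j$ be the largest level of an internal vertex. The internal vertices lie
in one cluster of level $j$ and meet its core, and $x,y$ lie in its boundary. This
proves the claim.

For a created cluster $C$, let $\delta_C(x,y)$ be the distance from $x$ to $y$ in
the digraph on $Z(C)\cup\{x,y\}$ that has all arcs with an end in $Z(C)$, with
lengths $\mu$. These lengths depend only on arcs of $H(C)$ and on clusters strictly
inside $C$. So the first property holds, and the value stays valid while $C$
survives. For the second property, cut the path at its vertices in $Z(C)$ and apply
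the claim to each piece.

To answer a query $(u,v)$, return the distance from $u$ to $v$ in the complete
digraph on $F=F(\{u,v\})$ with lengths $\mu$. If finite, this is the length of an
actual walk. Conversely, cut a shortest path at its vertices in $F$. By
Lemma~\ref{lem:prefix}, each piece is an arc or runs through a cluster that has
both ends of the piece in its boundary. So the claim applies to each piece, and the
answer is exact. All these computations take small time.
\end{proof}

\paragraph{Approximating treewidth without a promise.}
We postpone insertions that cannot be processed, following~\cite{EGIS96,KMNPS23}.

\begin{proof}[Proof of Theorem~\ref{thm:nopromise}]
Use the procedure of Appendix~\ref{app:sep}. On any input, it either returns a
valid separation or finds that its linear program is infeasible. So the algorithm
of Lemma~\ref{lem:cuttree} either returns a cut tree or \emph{fails}, and a failure
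proves that $H(C)$ has treewidth larger than $k$.

We run the data structure on a subgraph $G'$ of $G$, and keep the other edges in a
queue. A new edge joins the queue. A deleted edge is removed from the queue or from
$G'$. If a cluster $C$ created by a deletion fails, we \emph{flag} it and set
$Y(C)=Z(C)$, in an arbitrary order. Deletions never use cut trees, and
Section~\ref{sec:bags} needs only that the sets $Y(C)\supseteq Z(C)$ are small.

After each update, as long as there is no flagged cluster and the queue is not
empty, we try to insert the first edge of the queue. If some cluster fails during
the attempt, we undo the attempt and stop. A flagged cluster or a failed attempt
exhibits a subgraph of $G$ of treewidth larger than $k$, and we report this.
Otherwise $G'=G$, every cluster has a cut tree, and Theorem~\ref{thm:width}
applies. Each attempt takes small time. There is at most one failed attempt per
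update and at most one successful attempt per insertion.
\end{proof}

\section{A Deterministic Separator Procedure}\label{app:sep}

We prove the first part of Lemma~\ref{lem:sep}. Let $|J|=b$. For weights $w_v\ge0$
on the vertices of $M$, let $d(a,y)$ be the least total weight of a path from $a$
to $y$, including both ends. Consider the conditions
\[
\sum_v w_v\le k+1,\qquad\qquad
\sum_{y\in J}\min\{1,d(a,y)\}\ge b/3\quad\text{for all }a\in J .
\]
They can be written as a linear program of polynomial size. If $(P,Q)$ is
$\frac23$-balanced for $J$ and has order at most $k+1$, then the indicator vector
of $P\cap Q$ satisfies them. Fix any solution. If a fraction $q$ of $J$ is within
distance $\frac19$ of a vertex $a\in J$, then $\frac q9+(1-q)\ge\frac13$, so
$q\le\frac34$.

Start with $S=\emptyset$, and repeat the following while the remaining graph
contains a vertex $a\in J$. With distances taken in the remaining graph, let
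\[
I(r)=\{v:\ d(a,v)\le r\},\qquad\Gamma(r)=\{v:\ d(a,v)-w_v\le r<d(a,v)\}.
\]
For $r\ge0$, the set $I(r)\cup\Gamma(r)$ contains $a$ and all remaining neighbors
of $I(r)$. The function $f(r)=\frac{k+1}b+\int_0^r|\Gamma(\rho)|\,d\rho$ is at most
$\frac{k+1}b+w(I(r)\cup\Gamma(r))$. In particular $f(\frac19)\le(b+1)f(0)$. So
$f'(r)>9\ln(b+1)f(r)$ cannot hold throughout $[0,\frac19)$, and some $r$ in this
interval satisfies
\[
|\Gamma(r)|\le9\ln(b+1)\Bigl(\frac{k+1}b+w\bigl(I(r)\cup\Gamma(r)\bigr)\Bigr).
\]
There are only polynomially many different pairs $(I(r),\Gamma(r))$ to try. Add
such a set $\Gamma(r)$ to $S$, and delete $I(r)\cup\Gamma(r)$ from the graph.

There are at most $b$ rounds and the deleted sets are disjoint, so
$|S|\le18(k+1)\ln(b+1)$. Every component of $M-S$ that meets $J$ lies in one of the
sets $I(r)$, and so contains at most $\frac34b$ vertices of $J$. If some component
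has at least $\frac14b$ vertices of $J$, we put it alone on one side. Otherwise we
add components to one side until it has between $\frac14b$ and $\frac12b$ vertices
of $J$. The remaining components go to the other side, and $S$ goes to both. This
separation is $\frac34$-balanced for $J$ and has order $|S|$. Since $b=9s$, it
suffices that $18(k+1)\ln(9s+1)\le s$, which holds for some $s=O(k\log k)$.
\hfill$\Box$

\end{document}
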